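# Taylor coefficients of modular forms of degree 2 with character and central values of L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every Taylor coefficient of odd order of Igusa's form $\chi_5$ along the locus of products of elliptic curves has maximal rank. Correspondingly, $L(1/2,\mathrm{Sym}^2f\times g)\neq0$ for every newform $f$ of level 4 when $g$ is the newform of level 2 and weight 8. For the other Maass lifts with character, and for a large class of newforms $g$, the same holds with a bounded number of exceptions in each weight.

## 1. Introduction

In [CFG] Cléry, Faber and van der Geer use covariants of binary sextics to construct modular forms on $\Gamma_2=\mathrm{Sp}(4,\mathbb Z)$ with the character $\epsilon$ of order 2. Their construction depends on the order of vanishing along the locus $\mathcal A_{1,1}$ of products of elliptic curves, hence on the first term of the Taylor expansion along $\tau_{12}=0$. The present paper is about all the terms of this expansion.

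Let $F\in S_\kappa(\Gamma_2,\epsilon)$ have odd weight $\kappa$ and Fourier expansion
$$F=\sum_{n_1,r,n_2\ \rm odd}a(n_1,r,n_2)\,e^{\pi i(n_1\tau_1+r\tau_{12}+n_2\tau_2)}.$$
Define Gegenbauer polynomials by $(1-rs+ns^2)^{-l}=\sum_m C^l_m(r,n)s^m$. The $m$th *Taylor coefficient* of $F$ is
$$F_m=\sum C_m^{\kappa-1}(r,n_1n_2)\,a(n_1,r,n_2)\,e^{\pi i(n_1\tau_1+n_2\tau_2)}.$$
Up to a scalar this is the $m$th normal derivative, corrected by lower ones so as to be modular; see [EZ, §3]. It vanishes for even $m$. For odd $m$ it lies in $S_k(\Gamma_1,\epsilon)\otimes S_k(\Gamma_1,\epsilon)$, where $k=\kappa+m$, $\Gamma_1=\mathrm{SL}(2,\mathbb Z)$ and $S_k(\Gamma_1,\epsilon)=\eta^{12}M_{k-6}(\Gamma_1)$.

We write $\mathcal N_k$ for the set of newforms of weight $k$ on $\Gamma_0(4)$. It has $k/12+O(1)$ elements, and the $f(\tau/2)$ with $f\in\mathcal N_k$ form a basis of $S_k(\Gamma_1,\epsilon)$.

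We ask for the rank of the tensor $F_m$. For the Saito–Kurokawa lift of an eigenform $g$ of level 1, Ichino [I] and Chen [Ch] showed that the analogous rank counts the $f$ with $L(1/2,\mathrm{Sym}^2f\times g)\ne0$. This $L$-function has degree 6 and is a factor of a triple product:
$$L(s,f\times f\times g)=L(s,\mathrm{Sym}^2f\times g)\,L(s,g).$$
The closest non-vanishing results for $f$ of level 1 and growing weight $k$ are the following.

| central value | result | |
|---|---|---|
| $L(1/2,f)$, $4\mid k$ | non-zero for all $f$ | Jin [J] |
| $L(1/2,\mathrm{Sym}^2f)$ | non-zero for a positive proportion | see [BF] |
| $L(1/2,\mathrm{Sym}^2f\times g)$, $g$ of weight $2k-2$ | for at least about half of the $g$, non-zero for some $f$ | Liu–Young [LY] |

Mean values of the degree 6 functions are studied in [LS, BKY, AD]. For fixed $g$ we know of no earlier result giving a positive proportion of the $f$.

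Here we prove that $(\chi_5)_m$ has maximal rank for every odd $m$. We also prove that $L(1/2,f\times f\times g)\neq0$ for all $k$ and all $f\in\mathcal N_k$, where $g$ is the newform of level 2 and weight 8 (Theorem 8). For any non-zero Maass lift $F$ of odd weight with character, the corank of $F_m$ is bounded (Theorem 11). Finally, let $g$ be any newform of level $2N$, with $N$ odd, $a_g(2)<0$ and $L(1/2,g)\ne0$. Then the number of $f\in\mathcal N_k$ with $L(1/2,f\times f\times g)=0$ is bounded independently of $k$ (Theorem 12).

The method is 2-adic. In a polynomial model of the newforms, the eigenvalue equation for the Hecke operator $T_3$ turns out to be equivalent to a differential equation of order two on an annulus. A newform of level 4 provides two polynomial solutions, and the central value is governed by their Wronskian. The model for this argument is the classical fact that, for Hill's equation, the Wronskian of two Floquet solutions gives the group velocity. The need for two solutions restricts us to forms with character; see Remark 9.

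## 2. Polynomials and modular forms

Let $B$ be the algebra of Hamilton quaternions over $\mathbb Q$ and $\mathcal O$ the Hurwitz order, which has class number one. For odd $M>0$ let $\mathcal O(M)$ be the set of elements of norm $M$, and $\Lambda(M)$ the subset of those with integral coordinates. We write
$$\gamma=(r+\xi)/2,\qquad \xi=xi+yj+zk.$$
Let $\omega=e^{2\pi i/3}$, $\delta=\omega-\omega^2$ and $\chi=\left(\frac{-4}{\cdot}\right)$. Reduction to $\mathcal O/(1+i)=\mathbb F_4$ gives a cubic character $\psi$ of $\mathcal O_2^\times$. We have $\psi=1$ on $\Lambda(M)$. For the other $\gamma\in\mathcal O(M)$ the integers $r,x,y,z$ are odd, and we normalize $\psi$ by $\psi(\gamma)=\omega^{\chi(rxyz)}$.

The group $B^\times$ acts by conjugation on the pure quaternions, hence on
$$S=\mathbb C[x,y,z]/(x^2+y^2+z^2).$$
The graded piece $S_n$ is the irreducible representation of $\mathrm{SO}(3)$ of dimension $2n+1$. The normalizer of $\mathcal O$ acts through the octahedral group $\mathfrak S_4$, and $\Lambda(1)$ acts through the Klein group $V$. Put
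$$X=\tfrac13(x^2+\omega^2y^2+\omega z^2),\quad Y=\tfrac13(x^2+\omega y^2+\omega^2z^2),\quad Z=xyz.$$
Then
$$x^2=X+Y,\quad y^2=\omega X+\omega^2Y,\quad z^2=\omega^2X+\omega Y,\quad Z^2=X^3+Y^3.$$
The ring $S$ is free over $\mathbb C[X,Y]$ on the eight squarefree monomials in $x,y,z$. Averaging over $V$ is the projection $\pi$ onto the span of $1$ and $Z$.

For $n=2d+3e$ with $e\in\{0,1\}$ we identify $S_n^V=Z^e\,\mathbb C[X,Y]_d$ with $\mathbb C[X,Y]_d$. The group $\mathfrak S_4/V$ then acts through
$$\rho:(X,Y)\mapsto(\omega X,\omega^2Y)\quad\text{and}\quad (-1)^e\iota,\qquad\text{where } \iota:(X,Y)\mapsto(Y,X).$$
Let $W_n\subset S_n^V$ be the subspace on which $\mathcal O^\times$ acts by $\psi^{-1}$. On $\iota W_n$ it acts by $\psi$, so $W_n\cap\iota W_n=0$.

The Hecke operators
$$T_M=\frac{M^n}{8}\sum_{\gamma\in\Lambda(M)}\gamma$$
commute with $\mathfrak S_4$. By the Jacquet–Langlands correspondence [JL], the space $W_n$ has a basis $P_f$, indexed by $f\in\mathcal N_{2n+2}$, with $T_MP_f=a_f(M)P_f$. Indeed, the only representation of $\mathrm{PGL}(2,\mathbb Q_2)$ of conductor 4 corresponds to the two-dimensional representation of the quotient $\mathfrak S_3$ of $B_2^\times$. Likewise the $\rho$-invariants give the newforms of level 2; compare [OWY].

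Let $J_x=y\partial_z-z\partial_y$, $J_y=z\partial_x-x\partial_z$ and $J_z=x\partial_y-y\partial_x$. For $p$ in the space $\mathcal H_\nu$ of harmonic polynomials of degree $\nu$, let $J_p$ be the symmetrization of $p(J_x,J_y,J_z)$. It depends equivariantly on $p$. An *odd operator* is an operator on $S$ of the form
$$O=\frac18\sum_{\gamma\in\Lambda(M)}J_{p_\gamma}\gamma,\tag{1}$$
where $\gamma\mapsto p_\gamma$ is a map $\mathcal O(M)/\mathcal O^\times\to\mathcal H_\nu$ with $p_{u\gamma u^{-1}}=\mathrm{sgn}(u)\,u\,p_\gamma$ for $u\in\mathfrak S_4$. Then $uOu^{-1}=\mathrm{sgn}(u)O$, so $O$ preserves $S_n^V$ and $W_n$.

We denote by $c_f(O)$ the coefficient of $P_f$ in $OP_f$, and we put
$$b(r)=\sum_{\gamma\in\mathcal O(M),\ \mathrm{tr}\,\gamma=r}\psi(\gamma)\,p_\gamma(2\gamma-r).$$

**Lemma 1.** *For $2n\ge\nu$ there is a constant $c(\nu,n)\ne0$ such that every odd operator satisfies*
$$M^n\sum_{f\in\mathcal N_{2n+2}}c_f(O)=c(\nu,n)\sum_r b(r)\,C^{\nu+1}_{2n-\nu}(r,M).$$
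*If $b(r)\neq0$ for an odd $r$, then this sum is non-zero for some even $n$ and for some odd $n$.*

*Proof.* The projector onto $W_n$ is $\frac1{24}\sum_{u\in\mathcal O^\times}\psi(u)u$. Hence
$$\mathrm{tr}(O\,|\,W_n)=\tfrac13\sum_{\gamma\in\mathcal O(M)}\psi(\gamma)\,\mathrm{tr}(J_{p_\gamma}\gamma\,|\,S_n).$$
The function $N(\gamma)^n\,\mathrm{tr}(J_p\gamma\,|\,S_n)$ is a matrix coefficient of $\mathrm{Sym}^{2n}$, so it is a harmonic polynomial of degree $2n$ in $\gamma$. It depends equivariantly on $p$. The representation $\mathcal H_\nu$ occurs exactly once among such polynomials, namely as $p(\xi)\,C_{2n-\nu}^{\nu+1}(r,N(\gamma))$. So the two expressions are proportional.

The factor is non-zero as soon as some $J_p$ is non-zero on $S_n$. Take $p=v^\nu$ with $v$ an isotropic linear form. Then $J_p=J_v^\nu$, and $J_v$ has a single Jordan block of size $2n+1>\nu$. This proves the formula.

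Now consider $R(s)=\sum_r b(r)(1-rs+Ms^2)^{-\nu-1}$. Since $b(-r)=(-1)^\nu b(r)$, only the powers $s^{2n-\nu}$ occur in $R$. If their coefficients vanish for all $n$ of one parity, the set of poles of $R$ is stable under multiplication by $i$. The inverses of the poles are the numbers $(r\pm\sqrt{r^2-4M})/2$ with $b(r)\ne0$. So $\sqrt{4M-r^2}$ is an integer for each such $r$, which is impossible modulo 4 if $r$ is odd. ∎

## 3. The Hecke operator as a differential operator

We fix an isomorphism $\mathbb C\cong\mathbb C_2$ and let $\mathfrak o$ be the ring of integers. The image $S_{\mathfrak o}$ of $\mathfrak o[x,y,z]$ in $S$ is free over $\mathfrak o[X,Y]$ on the same eight monomials. In particular $\pi$ preserves $S_{\mathfrak o}$.

Regard $d$ and $\lambda$ as variables and put $\partial=t\,\partial/\partial t$. Let
$$\mathcal R\subset\mathcal A\subset\mathcal D$$
be the 2-adic completions of $\mathfrak o[d,\lambda]$, of $\mathfrak o[d,\lambda,t^{\pm1}]$, and of the ring of differential operators $\mathfrak o[d,\lambda,t^{\pm1}][\partial]$.

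We identify a form $P$ of degree $d$ with the polynomial $P(t,1)$. If $a+b=i+j$, the operator $X^aY^b\partial_X^i\partial_Y^j$ then becomes
$$t^{a-i}\prod_{l<i}(\partial-l)\prod_{l<j}(d-\partial-l),$$
with both products starting at $l=0$. Thus a series $\sum c_{ij}\partial_X^i\partial_Y^j$ defines an element of $\mathcal D$ if the $c_{ij}\in\mathfrak o[X,Y]$ are homogeneous of degree $i+j$ and tend to $0$. The $c_{ij}$ are determined by the action on $\mathbb C[X,Y]$. Conjugation by $\iota$ corresponds to the automorphism $A\mapsto A^\iota$ of $\mathcal D$ given by $t\mapsto1/t$ and $\partial\mapsto d-\partial$.

From now on $e$ is fixed and $d$ varies.

**Lemma 2.** *An odd operator acts on the spaces $S_{2d+3e}^V$ through an element $O\in\mathcal D[1/2]$ with $O^\iota=-O$.*

*Proof.* For an orthogonal substitution that sends $X,Y,Z$ to $X',Y',Z'$, Taylor's formula gives
$$Z^eP\ \longmapsto\ Z'^{\,e}\sum_{i,j}\frac{(X'-X)^i(Y'-Y)^j}{i!\,j!}\,\partial_X^i\partial_Y^jP.\tag{2}$$
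The rotation matrix of $\gamma\in\Lambda(M)$ is congruent to the identity modulo 2. So $X'-X$ and $Y'-Y$ lie in $4S_{\mathfrak o}$, and the coefficients in (2) lie in $2^{i+j}S_{\mathfrak o}$.

The derivations $J_x,J_y,J_z$ preserve $S_{\mathfrak o}$. Applying $J_{p_\gamma}$ therefore gives another such series with coefficients tending to $0$. Finally $O=\pi O$ on $S^V$, and $\pi$ sends these coefficients into $Z^e\mathbb C[X,Y]$ without increasing their norm. The relation $O^\iota=-O$ follows from the uniqueness of the coefficients. ∎

**Proposition 3.** *On $S_n^V$ with $n=2d+3e$ we have*
$$T_3=4(-3)^n\big(\phi(d)-\beta H\big),$$
*where $\phi$ is a polynomial, $\beta\neq0$ is a constant, and $H\in\mathcal D$ does not involve $\lambda$ and satisfies*
$$H^\iota=H,\qquad H\equiv\partial^2-d\,\partial\pmod{2\mathcal D}.$$

*Proof.* The 32 elements of $\Lambda(3)$ form the double coset $\Lambda(1)(i+j+k)\Lambda(1)$. The quaternion $i+j+k$ acts on pure quaternions as $-s$, where $s$ is the reflection that subtracts $\frac23\sigma$ from each coordinate and $\sigma=x+y+z$. So $T_3=4(-3)^n\pi s$. For $s$ we have
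$$X'-X=-\tfrac49\,\sigma\,(x+\omega^2y+\omega z),\qquad Y'-Y=-\tfrac49\,\sigma\,(x+\omega y+\omega^2z).$$
Moreover $\sigma^2=2(xy+yz+zx)\in2S_{\mathfrak o}$. By (2), the terms of order $l$ in $\pi s$ have 2-adic valuation at least
$$2l-v_2(l!)+\lfloor l/2\rfloor .$$
This is at least 6 for $l\ge3$.

The part of order at most 2 commutes with $\rho$ and $\iota$. It is therefore a symmetric polynomial of degree at most 2 in $X\partial_X$ and $Y\partial_Y$, say $\phi(d)+\beta\,\partial(d-\partial)$. It remains to show that $v_2(\beta)=5$.

The terms of higher order vanish in degree $d=2$. So $\beta$ is the eigenvalue of $\pi s$ on $Z^eXY$ minus its eigenvalue on $Z^eX^2$. Put
$$\mu=yz+\omega^2zx+\omega xy,\quad \mu'=yz+\omega zx+\omega^2xy,\quad\Sigma=x^3+y^3+z^3.$$
Then
$$-3X'=X-\tfrac43\mu,\qquad-3Y'=Y-\tfrac43\mu',\qquad-9Z'=Z-\tfrac{10}3\Sigma.$$
The projection $\pi$ kills $\mu$, $\mu'$ and $\Sigma$, and it sends
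$$\mu^2,\ \mu\mu',\ \Sigma\mu,\ \Sigma\mu',\ \Sigma\mu^2,\ \Sigma\mu\mu'\quad\text{to}\quad3X^2,\ -3XY,\ 3ZX,\ 3ZY,\ 6ZX^2,\ -6ZXY.$$
This gives the following eigenvalues.

| | $X^2$ | $XY$ | $ZX^2$ | $ZXY$ |
|---|---|---|---|---|
| $\pi s$ | $19/27$ | $-13/27$ | $23/729$ | $-521/729$ |
| $T_3$ | $228$ | $-156$ | $-276$ | $6252$ |

As a check, the last row lists $a(3)$ for the newforms of level 4 and level 2 in weights 10 and 16. We find $\beta=-2^5/27$ for $e=0$ and $\beta=-2^5\cdot17/729$ for $e=1$. ∎

## 4. The Wronskian

We need a form of Hensel's lemma for differential operators, in the spirit of Dwork and Robba [DR].

**Lemma 4.** *Every $A\in\mathcal D$ can be written uniquely as*
$$A=Q(H-\lambda)+a_1\partial+a_0,\qquad Q\in\mathcal D,\quad a_0,a_1\in\mathcal A.$$
*There is a unique $U\in\mathcal D$ such that $L=U(H-\lambda)$ has the form $\partial^2+l_1\partial+l_0$ with $l_0,l_1\in\mathcal A$. It satisfies $U\equiv1\pmod{2}$ and $U^\iota=U$.*

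*Proof.* Modulo 2 the operator $H-\lambda$ is monic of order two. So the map $(Q,a_1,a_0)\mapsto A$ is bijective modulo 2. Source and target are complete and torsion free, so the map is bijective. The case $A=\partial^2$ gives $U$ and its congruence. Since $L^\iota=U^\iota(H-\lambda)$ is also monic of order two, we have $U^\iota=U$. ∎

Let $\mathrm{CT}$ denote the constant term with respect to $t$. For $A\in\mathcal D$ we write
$$UA=Q(H-\lambda)+a_1\partial+a_0\tag{3}$$
and define $\mathrm{res}(A)=\mathrm{CT}(a_1)\in\mathcal R$. We extend this linearly to $\mathcal D[1/2]$.

For $f\in\mathcal N_{2n+2}$ let $\lambda_f$ be the eigenvalue of $H$ on $P_f$. It lies in $\mathfrak o$, because $H$ preserves $\mathfrak o[X,Y]_d$.

**Theorem 5.** *For fixed $n=2d+3e$ the numbers $\lambda_f$ are distinct. For each $f$ there is a number $\Omega_f$ with the following property. If $O$ is an odd operator and $O=A-A^\iota$ with $A\in\mathcal D[1/2]$, then*
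$$\mathrm{res}(A)(d,\lambda_f)=\Omega_f\,c_f(O).$$

*Proof.* We specialize the variables to $(d,\lambda_f)$. The operators then act on the Tate algebra $\mathbb C_2\langle t,t^{-1}\rangle$ of functions on $|t|=1$. On this algebra $A^\iota=\iota A\iota$, where $(\iota\varphi)(t)=t^d\varphi(1/t)$.

The polynomials $P=P_f$ and $P'=\iota P$ are independent solutions of $L\varphi=0$. An equation of order two has at most two independent solutions. So the $\lambda_f$-eigenspace of $H$ in $W_n$ is a line, which is the first assertion.

The Wronskian $w=P'\partial P-P\partial P'$ is a non-zero polynomial with $\partial w=-l_1w$. Comparing orders of vanishing, we see that $w$ has no zero with $|t|=1$. Hence $w$ is a unit in the Tate algebra, and we can define two linear forms
$$\ell(\varphi)=\mathrm{CT}\big(w^{-1}P'\cdot U\varphi\big),\qquad\ell'(\varphi)=\mathrm{CT}\big(w^{-1}P\cdot U\varphi\big).$$
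Lagrange's identity reads
$$w^{-1}P'\,L\varphi=\partial\big(w^{-1}(P'\partial\varphi-\varphi\,\partial P')\big).$$
The right side has constant term $0$, so $\ell$ vanishes on the image of $H-\lambda_f$. In particular it kills the basis vectors of $W_n$ other than $P$. With $\Omega_f=\ell(P)$ we obtain
$$\ell(OP)=\Omega_f\,c_f(O).$$

A direct computation gives $w(1/t)=t^{-2d}w(t)$. Together with $U^\iota=U$ and the invariance of $\mathrm{CT}$ under $t\mapsto1/t$, this shows that $\ell\circ\iota=\ell'$. Therefore
$$\ell(OP)=\ell(AP)-\ell'(AP')=\mathrm{CT}\Big(w^{-1}\big(P'\cdot UAP-P\cdot UAP'\big)\Big).$$
By (3) the inner bracket equals $a_1w$. So $\ell(OP)=\mathrm{CT}(a_1)$. ∎

## 5. Triple products

We use the following theorem of Harris and Kudla [HK]. Take three cuspidal representations of $\mathrm{PGL}(2)$ that transfer to $G=B^\times/\mathbb Q^\times$. If the integral over $G(\mathbb Q)\backslash G(\mathbb A)$ of some product $\varphi_1\varphi_2\varphi_3$ of forms in the three transfers is non-zero, then the triple product $L$-function is non-zero at the centre. For explicit formulas in squarefree level, see [BS].

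Let $g$ be a newform of weight $2\nu+2$ on $\Gamma_0(2N)$, with $N$ odd and $a_g(2)<0$. Its transfer is realized by functions $\mathbf g:\widehat B^\times\to\mathcal H_\nu$ on the finite ideles, with $\mathbf g(\gamma h)=\gamma\,\mathbf g(h)$ for $\gamma\in B^\times$. The sign of $a_g(2)$ means that $B_2^\times$ acts on these functions by the character $(-1)^{v_2(N(\cdot))}$.

Let $K=\prod_{l\ne2}\mathcal O_l^\times$. Given such a $\mathbf g$ and an element $\gamma_0\in\mathcal O(M)$, we put
$$p_\gamma=\int_{\{h\in K\,:\ h\gamma_0K=\gamma K\}}\mathbf g(h)\,dh,\tag{4}$$
with cosets taken away from 2. An element $u\in\mathfrak S_4$ is represented by a quaternion of norm 1 or 2, according to its sign. The substitution $h\mapsto uh$ then shows that (4) defines an odd operator $O$.

**Lemma 6.** *If $c_f(O)\ne0$, then $L(1/2,f\times f\times g)\neq0$.*

*Proof.* Let $\mathbf f$ and $\mathbf f'$ be the $S_n$-valued automorphic forms with values $P_f$ and $\iota P_f$ at $1$. Both belong to the transfer of $f$. Each coset $h\gamma_0K$ equals $\gamma K$ for exactly eight $\gamma\in\Lambda(M)$. So, for the invariant bilinear form on $S_n$,
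$$\langle OP_f,\iota P_f\rangle=\int_K\big\langle J_{\mathbf g(h)}\mathbf f(h\gamma_0),\mathbf f'(h)\big\rangle\,dh,$$
where again $\gamma_0$ is taken away from 2.

The integrand is left invariant under $B^\times$ and right invariant under $\mathcal O_2^\times$, and $\widehat B^\times=B^\times\widehat{\mathcal O}^\times$. Hence the right side is a finite sum of trilinear integrals as above.

The pairing of $W_n$ with $\iota W_n$ is perfect and the $T_M$ are self-adjoint. So the left side is a non-zero multiple of $c_f(O)$. ∎

## 6. The Taylor coefficients of Maass lifts

Let $\kappa\geq5$ be odd and $q=e^{2\pi i\tau}$. The *Maass lift* of a form $\sum c(D)q^{D/8}\in\eta^9M_{\kappa-5}(\Gamma_1)$ is the element of $S_\kappa(\Gamma_2,\epsilon)$ with coefficients
$$a(n_1,r,n_2)=\sum_{l\mid(n_1,r,n_2)}l^{\kappa-1}\chi(r/l)\,c\Big(\frac{4n_1n_2-r^2}{l^2}\Big),$$
see [M, GN]. The lift of $\eta^9$ is $\chi_5$.

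Put $\nu=\kappa-2$, and let $\mathcal H_\nu^-\subset\mathcal H_\nu$ consist of the symmetric polynomials that are odd in each variable. For $p\in\mathcal H_\nu^-$ the operator $J_p$ is odd, with $M=1$. We set
$$\vartheta_p=\sum_{x,y,z\in\mathbb Z}\chi(xyz)\,p(x,y,z)\,q^{(x^2+y^2+z^2)/8}.$$
Jacobi's identity gives $\vartheta_{xyz}=8\eta^9$. In the last section we show that the $\vartheta_p$ are exactly the elements of $\eta^9M_{\kappa-5}(\Gamma_1)$.

**Proposition 7.** *Let $F$ be the lift of $\vartheta_p$ and let $m$ be odd. Then $F_m$ is a non-zero constant times*
$$\sum_{f\in\mathcal N_{\kappa+m}}c_f(J_p)\,f(\tau_1/2)\,f(\tau_2/2).$$

*Proof.* Let $2n=m+\nu$. We apply Lemma 1 with $p_\gamma=p$ for all $\gamma$, so that $O=M^{-n}J_pT_M$ on $S_n$. Since $p(-\xi)=-p(\xi)$, we have $b(r)=0$ for even $r$. For odd $r$ we have $\psi(\gamma)=-\frac12+\frac\delta2\chi(rxyz)$, and the contribution of $-\frac12$ cancels for the same reason. So $b(r)=\frac\delta2\chi(r)c(4M-r^2)$. Up to a non-zero constant independent of $M$, it follows that
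$$\sum_fc_f(J_p)\,a_f(M)=\sum_r\chi(r)\,c(4M-r^2)\,C_m^{\kappa-1}(r,M).$$
Call the right side $\alpha(M)$. The coefficient of index $(n_1,n_2)$ in $F_m$ is
$$\sum_{l\mid(n_1,n_2)}l^{\kappa+m-1}\alpha(n_1n_2/l^2).$$
The Hecke relation for $a_f(n_1)a_f(n_2)$ finishes the proof. ∎

## 7. The case of $\chi_5$

**Theorem 8.** *For every odd $m$ the tensor $(\chi_5)_m$ has rank $\dim S_{m+5}(\Gamma_1,\epsilon)$. Let $g=\eta(\tau)^8\eta(2\tau)^8$. Then for every newform $f$ on $\Gamma_0(4)$, of any weight,*
$$L(1/2,f\times f\times g)\ne0\qquad\text{and}\qquad L(1/2,\mathrm{Sym}^2f\times g)\ne0.$$

*Proof.* The polynomial $xyz$ corresponds to $g$, the only newform of level 2 and weight 8. For $\gamma_0=1$ the operator given by (4) is a non-zero multiple of $J_{xyz}$. By Lemma 6 and Proposition 7 it suffices to show that $c_f(J_{xyz})\ne0$ for all $f$.

On functions of $X$ and $Y$ we have $J_x=2yzD_1$, $J_y=2zxD_2$ and $J_z=2xyD_3$, where
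$$D_1=\tfrac\delta3(\partial_X-\partial_Y),\quad D_2=\tfrac\delta3(\omega^2\partial_X-\omega\partial_Y),\quad D_3=\tfrac\delta3(\omega\partial_X-\omega^2\partial_Y).$$
This gives
$$J_xJ_yJ_z=8Z^2D_1D_2D_3+4y^2z^2D_1D_3+4x^2(y^2-z^2)D_2D_3+2(y^2-z^2)D_3.$$
Symmetrization keeps the part that commutes with $\rho$ and anticommutes with $\iota$. We find $J_{xyz}=-\frac\delta9(A-A^\iota)$ with
$$A=8(X^3+Y^3)\partial_X^3+18X^2\partial_X^2+9X\partial_X\qquad(e=0).$$
Conjugating by $Z=\sqrt{X^3+Y^3}$ gives the same formula for $e=1$, with
$$A=8(X^3+Y^3)\partial_X^3+54X^2\partial_X^2+81X\partial_X\qquad(e=1).$$

In both cases $A\equiv\partial\pmod{2\mathcal D}$. Since $U\equiv1$, we get $\mathrm{res}(A)\in1+2\mathcal R$, so all values of $\mathrm{res}(A)$ are units. Theorem 5 now shows that
$$\Omega_f\neq0\quad\text{and}\quad c_f(J_{xyz})\neq0\qquad\text{for all }f.\tag{5}$$
This completes the proof. ∎

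**Remark 9.** The first coefficient of rank 2 is $(\chi_5)_{13}$. The two newforms of weight 18 have $a(3)=-2940\pm192\sqrt{9361}$, and they occur with coefficients $120\,(1\pm165/\sqrt{9361})$.

The analogue of Theorem 8 for $\chi_{10}$ is false. Its Taylor coefficient of order 8 lies in the one-dimensional space $S_{18}(\Gamma_1)^{\otimes2}$, and it vanishes because $C_8^9(1,1)=C_8^9(0,1)=495$.

## 8. The general case

**Proposition 10.** *Let $O$ be an odd operator with $b(r)\neq0$ for some odd $r$. Then the number of $f\in\mathcal N_k$ with $c_f(O)=0$ is bounded independently of $k$.*

*Proof.* Fix $e$ and put $\Phi=\mathrm{res}(O/2)\in\mathcal R[1/2]$, using Lemma 2. By Theorem 5 and (5), we have $c_f(O)=0$ if and only if $\Phi(d,\lambda_f)=0$. Lemma 1 shows that $\Phi\ne0$.

The coefficients of $\Phi$ as a series in $\lambda$ generate an ideal of $\mathbb C_2\langle d\rangle$. This ideal is generated by a non-zero polynomial $\Delta$. So
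$$\Phi=\Delta(d)\sum_j\Phi_j(d)\lambda^j,$$
where the $\Phi_j$ tend to $0$ and generate the unit ideal. Hence there is a $c>0$ with $\max_j|\Phi_j(d)|\ge c$ for all $d\in\mathfrak o$. Choose $j_0$ such that $\|\Phi_j\|<c$ for $j>j_0$.

If $\Delta(d)\neq0$, then $\Phi(d,\cdot)$ has at most $j_0$ zeros in $\mathfrak o$ by Strassmann's theorem. The $\lambda_f$ are distinct, so there are at most $j_0$ exceptions in this weight. The zeros of $\Delta$ account for only finitely many weights. ∎

**Theorem 11.** *Let $F\in S_\kappa(\Gamma_2,\epsilon)$ be a non-zero Maass lift of odd weight. Then the corank of $F_m$ is bounded as $m$ runs through the odd integers.*

*Proof.* By Proposition 13 below, $F$ is the lift of some $\vartheta_p=\sum c(D)q^{D/8}$. Choose $D$ with $c(D)\neq0$. Then $D\equiv3\pmod 8$, so $D=4M-1$ with $M$ odd. The operator $O$ in the proof of Proposition 7 has $b(1)\neq0$, and $c_f(O)=M^{-n}a_f(M)c_f(J_p)$. Now apply Propositions 10 and 7. ∎

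**Theorem 12.** *Let $g$ be a newform of even weight on $\Gamma_0(2N)$, with $N$ odd, $a_g(2)<0$ and $L(1/2,g)\ne0$. There is a constant $C(g)$ such that, for every $k$, all but at most $C(g)$ of the $f\in\mathcal N_k$ satisfy*
$$L(1/2,f\times f\times g)\ne0\qquad\text{and}\qquad L(1/2,\mathrm{Sym}^2f\times g)\ne0.$$

*Proof.* By Lemma 6 and Proposition 10 it suffices to choose $\mathbf g$ and $\gamma_0$ in (4) such that $b(r)\ne0$ for an odd $r$.

Consider the fundamental discriminants $D<0$ with $D\equiv5\pmod8$ for which all primes dividing $N$ split. They satisfy $\chi_D(-2N)=1$, so $g\otimes\chi_D$ has root number $+1$. By Friedberg and Hoffstein [FH, Theorem B], a family of quadratic twists with finitely many prescribed local components and root number $+1$ contains a twist with non-zero central value. We fix such a $D$ and put $E=\mathbb Q(\sqrt D)$.

Choose an odd $r$ with $r^2\equiv D\pmod N$. Then $M=(r^2-D)/4$ is odd and divisible by $N$. The prime 2 is inert in $E$ and all maximal orders of $B$ are conjugate. So there is a $\gamma_0=(r+\xi_0)/2\in\mathcal O(M)$, and $\mathbb Z[\gamma_0]=\mathcal O_E$.

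Since $D$ is squarefree, $\gamma_0$ is primitive. Thus $R=\mathcal O\cap\gamma_0\mathcal O\gamma_0^{-1}$ is an Eichler order of level $M$ containing $\mathcal O_E$. We take for $\mathbf g$ the new vector for an Eichler order of level $N$ containing $R$.

For $h\in\widehat B^\times$ put $\Psi(h)=\psi(h_2^{-1}\gamma_0h_2)$ if $h^{-1}\gamma_0h\in\gamma_0K$ away from 2, and $\Psi(h)=0$ otherwise. The elements of $B$ with trace $r$ and norm $M$ form one conjugacy class, with centralizer $E^\times$. Unfolding (4) shows that $b(r)$ is a non-zero multiple of
$$\int_{E^\times\backslash\widehat B^\times}\Psi(h)\,\mathbf g(h)(\xi_0)\,dh.$$

We determine the support of $\Psi$. At an odd prime $l$ the condition implies that the lattice $h_l\mathbb Z_l^2$ is stable under $\mathcal O_E$, so $h_l\in E_l^\times\mathcal O_l^\times$. For $h_l\in\mathcal O_l^\times$ the condition says that $h_l\in R_l^\times$. Hence the support is the union of $\widehat E^\times\widehat R^\times$ and its right translate by a uniformizer of $B_2$.

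On the first set $\Psi=\psi(\gamma_0)$. On the second set $\Psi=\psi(\gamma_0)^{-1}$, and $\mathbf g$ changes sign. Since $r$ is odd we have $\psi(\gamma_0)\ne\psi(\gamma_0)^{-1}$. So $b(r)$ is a non-zero multiple of the toric period
$$\sum_{h\in E^\times\backslash\widehat E^\times/\widehat{\mathcal O}_E^\times}\mathbf g(h)(\xi_0).$$

The transfer of $g$ admits a non-zero $E_v^\times$-invariant linear form at every place $v$. Waldspurger's theorem [W] then says that the toric period is non-zero on this representation if and only if $L(1/2,g)L(1/2,g\otimes\chi_D)\neq0$, which is the case. By Gross and Prasad [GP, §2], as $D$ is prime to $2N$, the local forms do not vanish on the vector fixed by the units of an order of reduced discriminant $2N$ containing $\mathcal O_E$. Our $\mathbf g$ is such a vector, so $b(r)\ne0$. ∎

The theorem applies, for example, to every elliptic curve over $\mathbb Q$ of analytic rank zero with non-split multiplicative reduction at 2.

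## 9. The theta series $\vartheta_p$

The following fact was needed only for Theorem 11.

**Proposition 13.** *For odd $\nu\ge3$ the map $p\mapsto\vartheta_p$ is an isomorphism from $\mathcal H_\nu^-$ onto $\eta^9M_{\nu-3}(\Gamma_1)$.*

*Proof.* Let $e_2$ and $e_3$ be the elementary symmetric functions of $x^2,y^2,z^2$. By $p\mapsto p(\partial_x,\partial_y,\partial_z)|_0$, the space $\mathcal H^-_\nu$ is dual to the part of degree $\nu$ of $Z\,\mathbb C[e_2,e_3]\subset S$. Up to a non-zero constant, $\vartheta_p$ is the value of this linear form on $\vartheta(x)\vartheta(y)\vartheta(z)$, where
$$\vartheta(z)=\sum_r\chi(r)q^{r^2/8}e^{\pi irz}=2\pi i\,\eta^3z\exp\Big(-\sum_{j\ge1}G_{2j}\frac{z^{2j}}{2j}\Big)$$
and the $G_{2j}$ are the Eisenstein series of the lattice $\mathbb Z\tau+\mathbb Z$. By Waring's formula this product equals $(2\pi i)^3\eta^9Z\exp(\mathcal E/2)$ on the cone, with
$$\mathcal E=-\sum_{a+b\ge1}(-1)^a(a+b-1)!\;G_{4a+6b}\,\frac{e_2^ae_3^b}{a!\,b!}.$$

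We claim that $G_{2j}\in\mathbb Z_{(2)}[G_4,G_6]$ for $j\ge2$. The curve $(\wp'/2)^2=\wp^3-15G_4\wp-35G_6$ has the formal parameter $u=-2\wp/\wp'$. Both $u^2\wp$ and $dz/du$ are even power series in $u$ over $\mathbb Z[G_4,G_6]$ with constant term 1. So $z(u)$ has only odd denominators, and the same holds for $u(z)$ and for $\wp=z^{-2}+\sum_{j\ge2}(2j-1)G_{2j}z^{2j-2}$. This proves the claim.

Thus $\mathcal E$, and with it every $\mathcal E^l/l!$, is a divided power series in $e_2,e_3$ over $\mathbb Z_{(2)}[G_4,G_6]$. Only the terms with $l\le a+b$ in $\exp(\mathcal E/2)=\sum2^{-l}\mathcal E^l/l!$ contribute to the coefficient of $e_2^ae_3^b/a!\,b!$. After multiplication by $2^{a+b}$, this coefficient is therefore congruent to $G_4^aG_6^b$ modulo 2. So the coefficients with $4a+6b=\nu-3$ form a basis of $M_{\nu-3}(\Gamma_1)$. ∎
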